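\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Per}{\operatorname{Per}}

\title{How a soap film leaves a wire}
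\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q05, 35R35, 53A10}
\keywords{Soap films, sliding minimal sets, triple junctions, thin obstacle problem, two-valued functions}

\begin{document}

\begin{abstract}
We study soap films in $\R^3$ near the points where two sheets meet on a real analytic wire at $120^\circ$. We prove that the film is $C^{1,1/2}$, which is optimal, and that its triple curve leaves the wire only finitely many times. This answers a question of G.~David.
\end{abstract}

\maketitle

\section{Introduction}

This note is about the boundary behaviour of soap films spanning a wire $L\subset\R^3$. We model them by David's \emph{sliding minimal sets}: these are the sets whose area cannot be decreased by deformations that keep on $L$ the points lying on $L$. The notion adapts Almgren's \cite{Alm76}, and it covers the solutions of Reifenberg's problem and the supports of size minimizing currents. Away from the wire, the local structure of such sets is given by Taylor's theorem \cite{Tay76}. Along the wire much less is known. The expected shapes were discussed by Brakke \cite{Bra92} and by Lawlor and Morgan \cite{LM96}, and the minimal cones containing a straight wire have recently been classified by De Lellis and Glaudo \cite{DG1,DG2}. The known regularity results are due to David \cite{Dav22}, who described the film near half-planes, planes and unions of two half-planes.

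One of these cases is a free boundary problem. Suppose that a blow-up limit of the film at a point of $L$ is a \emph{sharp $\V$ cone}, that is, two half-planes forming an angle of $120^\circ$. By \cite{Dav22}, the film then has two main faces, which meet along a curve $\gamma$ of class $C^{1,\beta}$ for some small $\beta>0$. Where $\gamma$ lies on the wire, the two faces form an angle of at least $120^\circ$. Elsewhere $\gamma$ is a triple junction, and a thin third face joins it to the wire. This description puts no restriction on the closed set $\gamma\cap L$. David expects that, for minimal sets, some further rigidity prevents $\gamma$ from leaving the wire and returning to it infinitely many times; see \cite[Remark~1.7]{Dav22} and the comments on \cite[Theorem~8.4]{Dav18}. As far as we know, the question has remained open even for a straight wire.

We answer it for all real analytic wires, and we determine the optimal exponent $\beta$. A more precise statement, with the exact rate at which $\gamma$ leaves $L$, is given in Theorem~\ref{t:precise}.

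\begin{theorem}\label{t:main}
Let $L\subset\R^3$ be a real analytic curve and let $E$ be a sliding minimal set with boundary $L$. Assume that a blow-up limit of $E$ at $P_0\in L$ is a sharp $\V$ cone. Then, in a neighbourhood of $P_0$,
\begin{itemize}
\item[(i)] the curve $\gamma$ and all the faces of $E$ are of class $C^{1,1/2}$ up to the boundary;
\item[(ii)] $\gamma\cap L$ is either the point $P_0$, or an arc with an endpoint at $P_0$, or the whole of $L$. In particular, there are at most two thin faces.
\end{itemize}
\end{theorem}

Both conclusions are sharp. In the appendix we show that the exponent $1/2$ is attained by a sliding minimal set with a straight wire, and that (ii) fails for $C^\infty$ wires. David asks the same question near a plane containing the wire. That case is much simpler and is settled in Proposition~\ref{p:plane}. Together, the two results give a global finiteness theorem for the wires which are the model case of the existence theorem of David and Labourie \cite{DL25}.

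\begin{corollary}\label{c:global}
Let $L$ be a finite union of disjoint real analytic closed curves lying on the boundary of a convex body, and let $E\subset\R^3$ be a compact sliding minimal set with boundary $L$. Then $E$ has finitely many faces, triple curves and tetrahedral points, and $E\cap L$ has finitely many components.
\end{corollary}

We do not treat the other boundary cones, such as three half-planes meeting along the wire, nor films in higher codimension.

Our approach has a parallel in an idea of Focardi and Spadaro \cite{FS20}. They observed that a solution $u$ of the thin obstacle problem for the area functional should be studied through the two-valued function $\{u,-u\}$. For this function the unilateral boundary condition disappears and free boundary points become branch points, so that the theory of Simon and Wickramasekera \cite{SW16} applies. In our problem the third face forces $\gamma$ to stay on one side of the wire, which therefore acts as a thin obstacle. The film has no symmetry, but a two-valued structure survives at the level of the Gauss maps. We construct a complex function $V$ on a half-disc whose boundary values are
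\[
V=\Theta-i\sqrt3\,p .
\]
Here $\Theta$ is the excess of the angle between the main faces over $120^\circ$, and $p$ is the rate at which $\gamma$ moves away from the wire. Since $\Theta p=0$, the two-valued function $\{V,-V\}$ extends by reflection to the whole disc. It branches where the film leaves the wire.

The proof has four steps. In Section~\ref{s:coordinates} we introduce complex coordinates adapted to the wire, by means of a differential equation which goes back to Lewy \cite{Lew51}. In these coordinates $\dbar V$ is controlled by the slope of $\gamma$ relative to $L$. This slope has a second component $q$, normal to the thin faces, which has no counterpart in the thin obstacle problem and is not seen by $V$. The main new estimate is proved in Section~\ref{s:thin}. It shows that $q$ is of higher order, uniformly in the number and in the width of the thin faces. In Section~\ref{s:free} we can then apply the method of Hartman and Wintner \cite{HW53} to $V^2$, and in Section~\ref{s:optimal} we deduce the optimal regularity. Corollary~\ref{c:global} is proved in Section~\ref{s:global}. Squaring a complex gradient is Lewy's device for the linear thin obstacle problem in the plane \cite{Lew72}. Related complex methods have been developed for Bernoulli problems in \cite{DSV,FSV26}.

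\section{Preliminaries}\label{s:prelim}

We write $z=x+iy$ for points of $\C$, and we set $D_r:=\{|z|<r\}$ and $D_r^+:=D_r\cap\{y>0\}$. Balls of $\R^3$ centred at the origin are denoted by $\bB_r$. The dot is the complex \emph{bilinear} product of $\C^3$. Except in Proposition~\ref{p:smooth}, the wire $L$ is a real analytic embedded curve.

Let $E$ be closed in an open set of $\R^3$, and let $\bB$ be a closed ball in that open set. A \emph{sliding deformation} of $E$ in $\bB$ is a continuous homotopy $\Phi_t:E\to\R^3$, $t\in[0,1]$, such that $\Phi_0$ is the identity, $\Phi_1$ is Lipschitz, and for all $t$
\[
\Phi_t=\mathrm{id}\ \text{ on }E\setminus\bB,\qquad \Phi_t(E\cap\bB)\subset\bB,\qquad \Phi_t(E\cap L)\subset L .
\]
The set $E$ is \emph{sliding minimal} if $\cH^2(E\cap\bB)\le\cH^2(\Phi_1(E)\cap\bB)<\infty$ for all such deformations. We always assume that $E$ is the support of the restriction of $\cH^2$ to $E$.

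From now on $0\in L$ and $e_1$ is tangent to $L$ at $0$. The following definition records what we need from David's description.

\begin{definition}\label{d:V}
Let $\beta\in(0,1/2]$, and let $a_1,a_2,a_3$ be unit vectors orthogonal to $e_1$ with $a_1+a_2+a_3=0$. We say that $E$ is a \emph{$\V$-configuration with exponent $\beta$} if, near the origin, it is the union of the following minimal surfaces.
\begin{itemize}
\item[(V1)] Two \emph{main faces} $F_1,F_2$, of class $C^{1,\beta}$ up to their common boundary $\gamma$. The curve $\gamma$ passes through $0$ and is tangent to $e_1$ there. The inner unit conormals $\eta_1,\eta_2$ satisfy $\eta_k(0)=a_k$.
\item[(V2)] For each component of $\gamma\setminus L$, a \emph{thin face} bounded by this arc and by the corresponding arc of $L$. It is of class $C^1$ up to the boundary away from $\gamma\cap L$. It is a graph over the region of $\operatorname{span}(e_1,a_3)$ between the projections of the two arcs, with $L$ on the side towards which $a_3$ points. For every $\eps>0$, all these graphs are $\eps$-Lipschitz in a small enough neighbourhood of $0$.
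\end{itemize}
We also require that
\begin{itemize}
\item[(V3)] three faces meet at $120^\circ$ along $\gamma\setminus L$, and $\eta_1,\eta_2$ form an angle of at least $120^\circ$ on $\gamma\cap L$.
\end{itemize}
\end{definition}

The next theorem collects results of \cite{Dav22}; see Sections~1.2 and~2 there, and also \cite[Section~8]{Dav18}. They are first proved for a straight wire, and then extended in \cite{Dav22} to curves of class $C^{1,\eps}$.

\begin{theorem}[\cite{Dav22}]\label{t:david}
Let $E$ be sliding minimal and let $X$ be a blow-up limit of $E$ at $0\in E\cap L$. Then $X$ is a sliding minimal cone with boundary $\R e_1$. Its link is a finite union of arcs of great circles which, away from $\pm e_1$, end only at triple points with angles of $120^\circ$. Arcs ending at $e_1$, or at $-e_1$, form angles of at least $120^\circ$ there. Moreover, for some $\beta>0$, the following holds near $0$.
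\begin{itemize}
\item[(i)] If $X$ consists of one half-plane bounded by $\R e_1$, or of two such half-planes forming an angle in $(2\pi/3,\pi)$, then $E$ consists of one or two $C^{1,\beta}$ surfaces with boundary $L$.
\item[(ii)] If $X$ is a plane containing $\R e_1$, then $E$ is a Lipschitz graph over $X$.
\item[(iii)] If $X$ is a sharp $\V$ cone, then $E$ is a $\V$-configuration with exponent $\beta$.
\end{itemize}
\end{theorem}

We also use two classical regularity results. A \emph{$\Y$ cone} is the union of three half-planes meeting along a line at $120^\circ$.

\begin{theorem}\label{t:classical}
Let $\beta\in(0,1)$.
\begin{itemize}
\item[(i)] A Lipschitz minimal graph is of class $C^{1,\beta}$ up to any boundary arc of class $C^{1,\beta}$, and analytic up to any analytic boundary arc \cite{Nit69,GG84,Lew51}.
\item[(ii)] There are $\eps_0,C>0$ with the following property. Let three minimal surfaces in $\bB_1$ meet at $120^\circ$ along their common boundary, and assume that they are $\eps$-close in $C^{1,\beta}$ to the sheets of a $\Y$ cone, with $\eps\le\eps_0$. Then the common boundary is analytic, and its curvature is at most $C\eps$ in $\bB_{1/2}$.
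\end{itemize}
\end{theorem}

The analyticity in (ii) is \cite[Theorem~5.1]{KNS78}; see also \cite{Kru14}. Its proof transforms the problem into a quasilinear elliptic system on a half-disc with complementing boundary conditions. The curvature bound is the Schauder estimate \cite{ADN64} for the difference between the solution of this system and the flat one.

Finally, let $\cC g(z):=\frac1\pi\int_\C\frac{g(\xi)}{z-\xi}\,d\cH^2(\xi)$ be the Cauchy transform, so that $\dbar\,\cC g=g$.

\begin{lemma}\label{l:cauchy}
Let $\beta\in(0,1)$.
\begin{itemize}
\item[(i)] If $|g|\le|y|^{\beta-1}$ and $g$ is supported in a disc of radius $\rho$, then $\cC g$ is continuous and $|\cC g|\le C(\beta)\rho^\beta$.
\item[(ii)] If $|g|\le|z|^s|y|^{\beta-1}$ and $g$ is supported in $D_1$, where $s\ge0$ and $s+\beta\ne1$, then $|\cC g(z)-\cC g(0)|\le C(s,\beta)|z|^{\min\{1,s+\beta\}}$ in $D_1$.
\end{itemize}
\end{lemma}

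\begin{proof}
The integral of $|y|^{\beta-1}$ over any disc of radius $\delta$ is at most $C\delta^{1+\beta}$. Summing over dyadic annuli around $z$ gives (i). For (ii), the part of $g$ in $\{|\xi|<2|z|\}$ contributes at most $C|z|^{s+\beta}$ by (i). The remaining part contributes at most $C|z|\int_{|z|}^1t^{s+\beta-2}\,dt$.
\end{proof}

\section{Complex coordinates}\label{s:coordinates}

In Sections~\ref{s:coordinates}--\ref{s:optimal}, $E$ is a $\V$-configuration with exponent $\beta$; sliding minimality is not used. Constants may depend on $E$, $L$ and $\beta$. In this section we transfer the Gauss maps of the faces to a common half-disc.

\subsection{The triple curve}
Let $\ell$ be the arc length parametrization of $L$ with $\ell(0)=0$ and $\ell'(0)=e_1$. Choose an analytic orthonormal frame $n_1,n_2$ of the normal bundle of $L$ such that
\[
n(x,\theta):=\cos\theta\,n_1(x)+\sin\theta\,n_2(x)\qquad\text{satisfies}\qquad n(0,2\pi k/3)=a_k .
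\]
The functions $\ell,n_1,n_2$ extend holomorphically to a disc around $0$. We write
\[
\gamma(x)=\ell(x)+v(x)\quad\text{with}\quad v(x)\perp\ell'(x),\qquad K:=\{x:v(x)=0\},
\]
and we call $K$ the \emph{contact set}. By (V2), near $0$ we have
\begin{equation}\label{e:side}
v\cdot a_3\le-|v|/2 .
\end{equation}
Since $v$ is of class $C^1$, this gives $\dot v=0$ on $K$. Let $T$ be the unit tangent of $\gamma$, and set
\[
w:=T-(T\cdot\ell')\,\ell',\qquad \Lambda(r):=\max_{|x|\le r}|w(x)| .
\]
From $\ell'\cdot\dot\gamma=1-\ell''\cdot v$ and $v\cdot\dot v=|\dot\gamma|\,v\cdot w$ we obtain
\begin{equation}\label{e:v}
\dot v=w+O(|w|^2+|v|),\qquad |v(x)|\le C\int_0^{|x|}\Lambda(r)\,dr .
\end{equation}

Let $\mathsf R(x)$ be the rotation about $\ell'\times T$ which takes $\ell'$ to $T$; it is a smooth function of $x$ and $w$. We define small functions $\vartheta_1,\vartheta_2\in C^{0,\beta}$ by
\begin{equation}\label{e:eta}
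\eta_k=\mathsf R\,n(x,2\pi k/3+\vartheta_k).
\end{equation}
We set $\vartheta_3:=(\vartheta_1+\vartheta_2)/2$ and define $\eta_3$ by \eqref{e:eta} as well. Off $K$, this is the inner conormal of the thin face. Finally, let
\[
\Theta:=\vartheta_2-\vartheta_1,\qquad p:=-w\cdot n(x,\vartheta_3),\qquad q:=w\cdot\de_\theta n(x,\vartheta_3).
\]
The main faces form the angle $2\pi/3+\Theta$, and $|w|^2=p^2+q^2$. By (V3),
\begin{equation}\label{e:compl}
\Theta\ge0,\qquad\Theta=0\ \text{ off }K,\qquad p=q=0\ \text{ on }K .
\end{equation}
In particular, the functions $b_k:=\vartheta_k+i\,w\cdot\de_\theta n(x,2\pi k/3+\vartheta_k)$ satisfy, both on $K$ and off $K$,
\begin{equation}\label{e:b}
b_2-b_1=\Theta-i\sqrt3\,p,\qquad \frac{b_1+b_2}2=\vartheta_3-\frac i2\,q,\qquad b_3=\vartheta_3+iq .
\end{equation}

The aim of the section is to extend the functions $b_k$ almost holomorphically.

\begin{proposition}\label{p:chi}
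There are $R_0\in(0,1)$ and a Lipschitz function $h$ on $[-R_0,R_0]$, with $|v|/C\le h\le C|v|$, for which the following holds. There are continuous functions $\chi_1,\chi_2$ on $\overline{D_{R_0}^+}$ and $\chi_3$ on $S:=\overline{D_{R_0}^+}\cap\{y\le h(x)\}$, of class $C^1$ in the interior, such that
\begin{itemize}
\item[(i)] $\chi_k=b_k$ on $\{y=0\}$;
\item[(ii)] $|\chi_k|\le C|z|^\beta$, $\ |\nabla\chi_k|\le Cy^{\beta-1}$ and $|\dbar\chi_k|\le C\Lambda(|z|)\,y^{\beta-1}$;
\item[(iii)] $|\Im\chi_3|\le C|z|^\beta\Lambda(|z|)$ on $\{y=h(x)\}$.
\end{itemize}
\end{proposition}

\subsection{Coordinates on the faces}
The proof rests on three lemmas. The index $k=3$ refers to any of the thin faces, and all constants are independent of the face. We give each face the complex structure $J$ for which $JT=\eta_k$ on $\gamma$. The $\C^3$-valued form
\[
\omega_k(\xi):=\xi-iJ\xi
\]
satisfies $\omega_k\cdot\omega_k=0$, and it is holomorphic because the face is minimal.

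\begin{lemma}\label{l:zeta}
Let $\eps>0$. In a small enough neighbourhood of $0$, each face carries a holomorphic function $\zeta_k$ such that
\begin{equation}\label{e:ode}
d\zeta_k=\ell'(\zeta_k)\cdot\omega_k,\qquad \zeta_1(0)=\zeta_2(0)=0,\qquad\zeta_3(\ell(x))=x,
\end{equation}
and, for all points $P,P'$ of the face,
\begin{equation}\label{e:bilip}
\big|\zeta_k(P)-\zeta_k(P')-(P-P')\cdot(e_1+ia_k)\big|\le\eps|P-P'| .
\end{equation}
\end{lemma}

\begin{proof}
We cut the faces with a box of small size $r$. Each of them is then a graph of small slope over a region bounded by graphs of small slope. Hence it is simply connected, and any two of its points $P,P'$ are joined in it by a path of length at most $C|P-P'|$.

Take $x_*=0$ for a main face, and any $x_*$ with $\ell(x_*)$ in the face for a thin one. If $\zeta$ is a small bounded holomorphic function, the form $\ell'(\zeta)\cdot\omega_k$ is holomorphic, hence closed. Therefore
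\[
\zeta\longmapsto x_*+\int_{\ell(x_*)}^{\,\cdot}\ell'(\zeta)\cdot\omega_k
\]
is well defined, and for small $r$ it is a contraction in the uniform norm. Let $\zeta_k$ be its fixed point. Along the wire $\ell'\cdot\omega_3(\ell')=1$, so $\zeta_3\circ\ell$ and the identity solve the same Cauchy problem. Finally, $\ell'(\zeta_k)\cdot\omega_k(\xi)$ is uniformly close to $\xi\cdot(e_1+ia_k)$ for unit tangent vectors $\xi$. Integrating along the paths above gives \eqref{e:bilip}.
\end{proof}

We fix a small $\eps$ and use $\zeta_k$ as a coordinate. Since $\omega_k\cdot\omega_k=0$, the vector $N:=i(\omega_k/d\zeta_k-\ell'(\zeta_k))$ satisfies $N\cdot\ell'(\zeta_k)=0$ and $N\cdot N=1$. It is also close to $a_k$. Hence there is a unique small holomorphic function $\varphi_k$ of $\zeta_k$ such that
\begin{equation}\label{e:bjorling}
\omega_k=\big(\ell'(\zeta_k)-i\,n(\zeta_k,2\pi k/3+\varphi_k)\big)\,d\zeta_k .
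\end{equation}
Explicitly,
\begin{equation}\label{e:phi}
e^{i(2\pi k/3+\varphi_k)}=i\,\frac{\omega_k\cdot(n_1+in_2)(\zeta_k)}{\omega_k\cdot\ell'(\zeta_k)} .
\end{equation}
Along the wire $N=J\ell'$ is real. Thus $\varphi_3$ is real on the real axis.

We set $z_k(x):=\zeta_k(\gamma(x))$. For $x\in K$ we agree that $z_3(x):=x$ and $\varphi_3(x):=\vartheta_3(x)$.

\begin{lemma}\label{l:boundary}
The function $h:=-\Im z_3$ is comparable to $|v|$. The functions $z_k$ are Lipschitz, and
\begin{equation}\label{e:zdot}
|\dot z_k(x)-1|\le C\Lambda(|x|)\qquad\text{(off $K$ if $k=3$).}
\end{equation}
Moreover, the errors $\cE_k:=\varphi_k\circ z_k-b_k$ vanish at $0$, and for all small $r$
\begin{equation}\label{e:err}
[\cE_k]_{C^{0,\beta}([-r,r])}\le C\Lambda(r).
\end{equation}
\end{lemma}

\begin{proof}
We apply \eqref{e:bilip} to $\gamma(x)$ and $\ell(x)$. Together with \eqref{e:side}, this gives the claim on $h$ and the bound $|z_3-x|\le C|v|$. By \eqref{e:ode},
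\[
\dot z_k=|\dot\gamma|\;\ell'(z_k)\cdot(T-i\eta_k).
\]
Since $|\dot\gamma|\,\ell'(x)\cdot T=1-\ell''\cdot v$ and $|\ell'(x)\cdot\eta_k|\le|w|$, we get
\[
|\dot z_k-1|\le C\big(|w|+|v|+|z_k-x|\big).
\]
Now \eqref{e:zdot} follows from \eqref{e:v}, using Gronwall's lemma if $k=1,2$. The function $z_3-x$ is continuous and vanishes on $K$. Hence, for all three indices, $z_k-x$ is $C\Lambda(r)$-Lipschitz on $[-r,r]$ and vanishes at $0$.

The value $\varphi_k(z_k(x))$ is obtained by inserting $z_k(x)$ and $T-i\eta_k$ in \eqref{e:phi}; with our conventions this is also true for $k=3$ and $x\in K$. Therefore $\cE_k=H_k(x,\vartheta_k,w,z_k-x)$ for a smooth function $H_k$, where $w$ is expressed in the frame $n_1,n_2$. We compute $H_k$ when its last argument is zero. Let $\theta=2\pi k/3+\vartheta_k$, $\hat\eta=n(x,\theta)$ and $\hat\nu=\de_\theta n(x,\theta)$. Then $n_1+in_2=e^{i\theta}(\hat\eta+i\hat\nu)$ and
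\[
T-i\eta_k=(1+i\,w\cdot\hat\eta)\,\ell'+w-i\hat\eta+O(|w|^2).
\]
The right hand side of \eqref{e:phi} thus equals $e^{i\theta}(1-w\cdot\hat\nu+O(|w|^2))$. This means that $H_k(x,\vartheta,w,0)=O(|w|^2)$.

Consequently, the derivatives of $H_k$ in its first three arguments are $O(|w|+|z_k-x|)$, and the derivative in the last one is bounded. Since $w$ and $\vartheta_k$ are in $C^{0,\beta}$, we obtain \eqref{e:err}.
\end{proof}

By \eqref{e:zdot}, each curve $z_k$ is a graph of small slope over the real axis. The image of a main face lies above $z_k$. The image of a thin face is the region between an arc of $z_3$ and the real axis.

\begin{lemma}\label{l:grad}
For small $|x|$ and $y>0$, with $y\le h(x)$ if $k=3$, we have
\begin{equation}\label{e:grad}
|\varphi_k'(z_k(x)+iy)|\le Cy^{\beta-1}.
\end{equation}
Moreover, the unit normals of the thin faces are uniformly $\beta$-H\"older continuous.
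\end{lemma}

\begin{proof}
For $k=1,2$ the function $\varphi_k$ is in $C^{0,\beta}$ by \eqref{e:phi}, and \eqref{e:grad} is Cauchy's estimate.

For $k=3$ we extend $\varphi_3$ by Schwarz reflection to the union $\Omega$ of the image of the face and its mirror image. The function $\Re\varphi_3$ is bounded and harmonic in $\Omega$. Its values on the two curved sides of $\Omega$ are uniformly $\beta$-H\"older continuous by Lemma~\ref{l:boundary}. If $\zeta_0=z_3(x_0)$ is on the lower side, then $\Omega$ lies in the sector $|\arg(-i(\zeta-\zeta_0))|<3\pi/4$. In this sector the harmonic function $\Re[(-i(\zeta-\zeta_0))^\beta]$ is comparable to $|\zeta-\zeta_0|^\beta$. The maximum principle gives
\[
|\Re\varphi_3(\zeta)-\Re\varphi_3(\zeta_0)|\le C|\zeta-\zeta_0|^\beta\qquad\text{in }\Omega .
\]
The two cusps of $\Omega$ may be disregarded because $\varphi_3$ is bounded. If the face was cut by the box, the cut lies at a fixed distance from $\zeta_0$ and only affects $C$. The interior gradient estimate for $\Re\varphi_3$ now gives \eqref{e:grad}.

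Integrating \eqref{e:grad}, and using the H\"older continuity of $\varphi_3\circ z_3$, we see that $\varphi_3$ is uniformly $\beta$-H\"older continuous. By \eqref{e:bjorling}, so is the normal.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:chi}]
Set $\psi_k(x+iy):=\varphi_k(z_k(x)+iy)$. Then $\dbar\psi_k=\frac12(\dot z_k-1)\varphi_k'$. By \eqref{e:zdot} and \eqref{e:grad},
\[
|\nabla\psi_k|\le Cy^{\beta-1},\qquad|\dbar\psi_k|\le C\Lambda(|z|)\,y^{\beta-1}.
\]
Moreover, $\psi_k=b_k+\cE_k$ on $\{y=0\}$, and $\psi_3$ is real on $\{y=h(x)\}$. We extend the errors to $\{y>0\}$ by
\[
\tilde\cE_k(z):=\frac1{2y}\int_{c(z)-y}^{c(z)+y}\cE_k(t)\,dt,\qquad c(z):=\Big(1-\frac y{|z|}\Big)x .
\]
The function $c$ is Lipschitz, and it is chosen so that the interval of integration lies in $[-|z|,|z|]$. Hence \eqref{e:err} gives
\[
|\tilde\cE_k|\le C|z|^\beta\Lambda(|z|),\qquad|\nabla\tilde\cE_k|\le C\Lambda(|z|)\,y^{\beta-1}.
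\]
The functions $\chi_k:=\psi_k-\tilde\cE_k$ have all the required properties; the first bound in (ii) follows from the second one and from $|b_k(x)|\le C|x|^\beta$.
\end{proof}

\section{The estimate on the thin faces}\label{s:thin}

Here we show that the component $q$ of the slope of $\gamma$ is of higher order than the slope itself. It is essential for the next section that the constant does not depend on the order of vanishing.

\begin{proposition}\label{p:q}
Let $\lambda\ge0$ and $M>0$, and assume that $\Lambda(r)\le Mr^\lambda$ for all $r\le R_0$. Then
\begin{equation}\label{e:q}
|q(x)|\le CM|x|^{\lambda+\beta}\qquad\forall\;|x|\le R_0/3,
\end{equation}
where $C$ is independent of $\lambda$ and $M$.
\end{proposition}

\begin{proof}
Fix $x_0\notin K$ with $|x_0|\le R_0/3$, and set
\[
\rho:=\frac{|x_0|}{\lambda+1},\qquad\mu:=M|x_0|^\lambda,\qquad I:=(x_0-\rho,x_0+\rho),\qquad Q:=I\times(0,\rho).
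\]
The rectangle $Q$ lies in $D_r$ with $r:=|x_0|+2\rho\le3|x_0|$, and $r^\lambda\le e^2|x_0|^\lambda$. By the assumption and \eqref{e:v},
\begin{equation}\label{e:H}
\Lambda(r)\le e^2\mu,\qquad H:=\sup_Ih\le\frac{CMr^{\lambda+1}}{\lambda+1}\le C\mu\rho .
\end{equation}
We have to prove that $|q(x_0)|\le C|x_0|^\beta\mu$. Since $|q(x_0)|\le C|x_0|^\beta$ in any case, we may assume that $\mu$ is small, and hence that $H<\rho$.

We first remove the $\dbar$-errors. Let $A:=(\chi_1+\chi_2)/2$ on $Q$ and $B:=\chi_3$ on $Q\cap S$. By \eqref{e:b}, on $I$ the function $2A+B$ is real and $A-B$ is purely imaginary. Let $g_A$ and $g_B$ be the extensions by zero of $\dbar A$ and $\dbar B$. For $g$ supported in $\overline Q$, set
\[
\cC_\pm g(z):=\cC g(z)\pm\overline{\cC g(\bar z)} .
\]
Then $\dbar\,\cC_\pm g=g$ in $\{y>0\}$. On the real axis $\cC_+g$ is real and $\cC_-g$ is purely imaginary. We define
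\begin{gather*}
X:=\cC_+(2g_A+g_B),\qquad Y:=\cC_-(g_A-g_B),\\
A_0:=A-\tfrac13(X+Y),\qquad B_0:=B-\tfrac13(X-2Y).
\end{gather*}
By Proposition~\ref{p:chi}(ii), Lemma~\ref{l:cauchy}(i) and \eqref{e:H}, the functions $X$ and $Y$ are continuous and
\begin{equation}\label{e:XY}
|X|+|Y|\le C\mu\rho^\beta .
\end{equation}
The functions $A_0$ and $B_0$ are holomorphic. On $I$ it is still true that $2A_0+B_0$ is real and $A_0-B_0$ is purely imaginary. By Schwarz reflection, $A_0$ and $B_0$ are therefore smooth up to $I\setminus K$.

Next we unfold the thin faces below the real axis. On the closure of the open set
\[
G:=\{x\in I,\ -h(x)<y<\rho\}
\]
we define
\[
u(x,y):=\begin{cases}-2\Im A_0(x+iy)&\text{if }y\ge0,\\ \Im B_0(x-iy)&\text{if }y\le0 .\end{cases}
\]
The two expressions agree for $y=0$. Thus $u$ is continuous on $\overline G$, and it is harmonic in $G\setminus\{y=0\}$. Since $\Re A_0=\Re B_0$ on $I$, the Cauchy--Riemann equations give
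\begin{equation}\label{e:trans}
\de_yu(x,0^+)=2\,\de_yu(x,0^-)\qquad\forall\;x\in I\setminus K .
\end{equation}
The points of $K$ belong to $\de G$. By Hopf's lemma, piecewise harmonic functions satisfying \eqref{e:trans} obey the maximum principle in $G$.

By Proposition~\ref{p:chi}, \eqref{e:H} and \eqref{e:XY}, we have
\[
|u|\le C|x_0|^\beta\ \text{ in }\overline G,\qquad|u|\le C|x_0|^\beta\mu\ \text{ on }\{y=-h(x)\}.
\]
Consider the barrier
\[
\Psi(x,y):=\frac{(x-x_0)^2-y^2}{\rho^2}+\frac2\rho\big(2H+y+\max\{y,0\}\big).
\]
It is harmonic off $\{y=0\}$ and satisfies \eqref{e:trans}. Since $H<\rho$, we have $\Psi\ge(x-x_0)^2/\rho^2$ for $-H\le y\le\rho$. Moreover, $\Psi\ge3$ for $y=\rho$. Hence $|u|\le C|x_0|^\beta(\mu+\Psi)$ on $\de G$, and therefore in $G$. In particular, by \eqref{e:H},
\[
|u(x_0,0)|\le C|x_0|^\beta\Big(\mu+\frac{4H}\rho\Big)\le C|x_0|^\beta\mu .
\]
Finally, $|q(x_0)-u(x_0,0)|\le C\mu\rho^\beta$ by \eqref{e:b} and \eqref{e:XY}.
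\end{proof}

\section{The structure of the free boundary}\label{s:free}

We now describe the contact set. In view of Theorem~\ref{t:david}, the following result contains Theorem~\ref{t:main}(ii). The three families of exponents are the homogeneities of the planar solutions of the linear thin obstacle problem listed in \cite[Section~6]{FS20}.

\begin{theorem}\label{t:precise}
Let $E$ be a $\V$-configuration with exponent $\beta$. Then either $v\equiv0$ and $\Theta\equiv0$ near $0$, or one of the following holds near $0$ for some integer $m\ge1$:
\begin{itemize}
\item[(a)] $K$ is a closed half-interval with endpoint $0$, and we set $\kappa:=2m-1/2$;
\item[(b)] $K=\{0\}$, and we set $\kappa:=2m$;
\item[(c)] $K$ is a neighbourhood of $0$, and we set $\kappa:=2m+1$.
\end{itemize}
In these three cases, $m$ and a constant $c_0>0$ are determined by
\begin{align}
\dot v(x)&=-\kappa c_0\operatorname{sgn}(x)\,|x|^{\kappa-1}a_3+O(|x|^{\kappa-1+\beta})&&\text{off }K,\label{e:asv}\\
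\Theta(x)&=\sqrt3\,\kappa c_0\,|x|^{\kappa-1}+O(|x|^{\kappa-1+\beta})&&\text{on }K.\label{e:asT}
\end{align}
\end{theorem}

\subsection{The two-valued function}
Let $V:=\chi_2-\chi_1$. By \eqref{e:compl} and \eqref{e:b}, on the real axis
\begin{equation}\label{e:Vbdry}
V=\Theta-i\sqrt3\,p,\qquad\Theta p=0,
\end{equation}
and so $\overline V=\pm V$ there. Hence $\{V,-V\}$ extends continuously to $D_{R_0}$ by reflection. Equivalently, the function
\[
U(z):=\begin{cases}V(z)^2&\text{if }y\ge0,\\ \overline{V(\bar z)}^{\,2}&\text{if }y\le0\end{cases}
\]
is continuous. By Proposition~\ref{p:chi}(ii), it belongs to $W^{1,1}(D_{R_0})$. Setting
\[
\cN(r):=\sup_{D_r^+}|V|+\Lambda(r),
\]
we have
\begin{equation}\label{e:dbarU}
|U(z)|\le\cN(|z|)^2,\qquad|\dbar U(z)|\le C\,\cN(|z|)^2\,|y|^{\beta-1}.
\end{equation}
Conversely, since $|w|\le|V|+|q|$ on the real axis,
\begin{equation}\label{e:N}
\cN(r)\le2\sup_{D_r}|U|^{1/2}+\max_{|x|\le r}|q(x)| .
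\end{equation}
Together with Proposition~\ref{p:q}, these inequalities form a closed system.

\begin{lemma}\label{l:step}
Let $j\ge0$ be an integer, and assume that $\cN(r)=O(r^{j/2})$. Then
\begin{equation}\label{e:expansion}
U(z)=c\,z^j+O(|z|^{j+\beta})
\end{equation}
for some $c\in\R$. If $c=0$, then $\cN(r)=O(r^{(j+1)/2})$.
\end{lemma}

\begin{proof}
Let $f:=U/z^j$ and $g:=z^{-j}\dbar U$ in $D_{R_0}$, with $g$ extended by zero. By \eqref{e:dbarU}, $f$ is bounded and $|g|\le C|y|^{\beta-1}$. The function $f-\cC g$ is bounded and holomorphic in the punctured disc, hence in the disc. Lemma~\ref{l:cauchy}(ii) with $s=0$ gives \eqref{e:expansion}. The constant $c$ is real because $U$ is real on the real axis.

Assume that $c=0$, and that $\cN(r)=O(r^{(j+s)/2})$ for some $s\in[0,1)$ with $s+\beta\ne1$. Then $|g|\le C|z|^s|y|^{\beta-1}$. By Lemma~\ref{l:cauchy}(ii), $U=O(|z|^{j+s'})$ with $s':=\min\{1,s+\beta\}$. By Proposition~\ref{p:q}, $q=O(|x|^{(j+s)/2+\beta})$. Hence \eqref{e:N} gives $\cN(r)=O(r^{(j+s')/2})$. We start from $s=0$, and we decrease $s$ slightly if $s+\beta=1$. After finitely many steps $s'=1$.
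\end{proof}

\begin{lemma}\label{l:ucp}
If $\cN(r)=O(r^{j/2})$ for every $j$, then $\cN(r)=0$ for small $r$.
\end{lemma}

\begin{proof}
Let $M_j:=\sup_{r\le R_0}r^{-j/2}\cN(r)$, which is finite, and let $R\le R_0/3$. In this proof the constants are independent of $j$ and $R$.

Let $f:=U/z^j$, and let $g$ be equal to $z^{-j}\dbar U$ in $D_R$ and to zero elsewhere. By \eqref{e:dbarU} and Lemma~\ref{l:cauchy}(i), $|\cC g|\le CR^\beta M_j^2$. The maximum principle for the holomorphic function $f-\cC g$ gives
\[
\sup_{D_R}|f|\le CR^{-j}+CR^\beta M_j^2 .
\]
By Proposition~\ref{p:q}, $|q(x)|\le CR^\beta M_j|x|^{j/2}$ for $|x|\le R$. Hence \eqref{e:N} yields
\[
r^{-j/2}\cN(r)\le CR^{-j/2}+CR^{\beta/2}M_j
\]
for $r\le R$. The same bound is trivial for $R\le r\le R_0$. We fix $R$ so that $CR^{\beta/2}\le1/2$, and we obtain $M_j\le2CR^{-j/2}$. Thus $\cN(r)\le2C(r/R)^{j/2}$ for all $j$, and $\cN(r)=0$ for $r<R$.
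\end{proof}

\subsection{Proof of Theorem~\ref{t:precise}}
We apply Lemma~\ref{l:step} repeatedly, starting from $j=0$. If $c=0$ at every step, then $w$ and $\Theta$ vanish near $0$ by Lemma~\ref{l:ucp}, and so does $v$ by \eqref{e:v}.

Otherwise there is $j$ such that $\cN(r)=O(r^{j/2})$ and \eqref{e:expansion} holds with $c\ne0$. Since $U(0)=0$, we have $j\ge1$. By \eqref{e:Vbdry},
\[
\Theta^2-3p^2=c\,x^j\big(1+O(|x|^\beta)\big).
\]
Consider one of the two sides of the origin, and recall \eqref{e:compl}. If $cx^j>0$ on this side, then $\Theta>0$, and the side is contained in $K$. If $cx^j<0$, then $p\ne0$, and the side is disjoint from $K$; we then call it \emph{free}.

Set $\kappa:=1+j/2$ and $\kappa c_0:=\sqrt{|c|/3}$. Then \eqref{e:asT} is immediate. On a free side $p$ has constant sign and $|p|=\kappa c_0|x|^{\kappa-1}+O(|x|^{\kappa-1+\beta})$. Moreover, $q=O(|x|^{\kappa-1+\beta})$ by Proposition~\ref{p:q}, and $n(x,\vartheta_3)=a_3+O(|x|^\beta)$. Hence, by \eqref{e:v},
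\[
\dot v=-p\,a_3+O(|x|^{\kappa-1+\beta}).
\]
By \eqref{e:side}, $p$ has the sign of $x$. This proves \eqref{e:asv}.

It remains to identify $j$. The function $V$ is continuous and has no zeros in a small punctured closed half-disc. Hence $V=\alpha z^{j/2}(1+o(1))$ there, with $\alpha^2=c$. The limit of $V/|V|$ along the negative axis is therefore $i^j$ times its limit along the positive axis. By \eqref{e:Vbdry}, $V/|V|$ equals $1$ on a side contained in $K$, $-i$ on a free right side, and $i$ on a free left side. So, modulo $4$, we have $j\equiv1$ if exactly one side is free, $j\equiv2$ if both are, and $j\equiv0$ if none is. These are the cases (a), (b) and (c). \qed

\section{Optimal $C^{1,1/2}$-regularity}\label{s:optimal}

Theorem~\ref{t:precise} tells us the exact width of the thin faces. Combining it with the interior estimate for triple junctions, we can improve the exponent $\beta$.

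\begin{proposition}\label{p:boot}
A $\V$-configuration with exponent $\beta$ is also a $\V$-configuration with exponent
\[
\alpha:=\min\Big\{\frac12,\ \frac{1+2\beta}{4-\beta}\Big\}.
\]
\end{proposition}

\begin{proof}
By Theorem~\ref{t:classical}(i), it suffices to prove that $\dot v\in C^{0,\alpha}$ near $0$. Since $\dot v=0$ on $K$, we only need to consider a free side. Let $\cR$ be the remainder in \eqref{e:asv}. The leading term in that formula is in $C^{0,1/2}$, because $\kappa\ge3/2$.

Let $x$ be on the free side. By \eqref{e:asv}, $\rho:=|v(x)|/2$ is comparable to $|x|^\kappa$. The ball of radius $\rho$ centred at $\gamma(x)$ does not meet $L$. We rescale it to unit size. By (V1) and Lemma~\ref{l:grad}, the three faces become $C\rho^\beta$-close in $C^{1,\beta}$ to a $\Y$ cone. By Theorem~\ref{t:classical}(ii), the curvature of $\gamma$ at $\gamma(x)$ is at most $C\rho^{\beta-1}$, and so $|\ddot v(x)|\le C|x|^{-\kappa(1-\beta)}$. The derivative of the leading term in \eqref{e:asv} obeys the same bound, because $\kappa(2-\beta)\ge2$. Therefore
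\[
|\cR(x)|\le C|x|^{\kappa-1+\beta},\qquad|\dot\cR(x)|\le C|x|^{-\kappa(1-\beta)} .
\]
Let $x'$ be on the same side, with $|x|/2\le|x'|\le|x|$. Interpolating the two bounds, we get
\[
|\cR(x)-\cR(x')|\le C|x-x'|^\alpha\,|x|^{(1-\alpha)(\kappa-1+\beta)-\alpha\kappa(1-\beta)} .
\]
The last exponent is nonnegative. Indeed, $(\kappa-1+\beta)/\kappa\ge(1+2\beta)/3$ because $\kappa\ge3/2$, and $(1-\alpha)(1+2\beta)\ge3\alpha(1-\beta)$ by the choice of $\alpha$. If instead $|x'|\le|x|/2$, the first bound alone gives $|\cR(x)-\cR(x')|\le C|x-x'|^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Theorem~\ref{t:david}, $E$ is a $\V$-configuration with some exponent $\beta>0$, and (ii) follows from Theorem~\ref{t:precise}. Three applications of Proposition~\ref{p:boot} give the exponents $1/4$, $2/5$ and $1/2$. This proves (i) for $\gamma$ and for the main faces. For the thin faces we apply Lemma~\ref{l:grad} with $\beta=1/2$.
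\end{proof}

In particular, the expansions \eqref{e:asv} and \eqref{e:asT} always hold with $\beta=1/2$.

\section{Wires on a convex body}\label{s:global}

Before proving Corollary~\ref{c:global}, we settle the case of a plane containing the wire. Here a direct argument suffices, since a film which does not wet the whole wire can slide off it.

\begin{proposition}\label{p:plane}
Let $E$ be sliding minimal, and assume that a blow-up limit of $E$ at $0\in L$ is a plane containing $\R e_1$. Then, near $0$, either $E$ is the union of two analytic surfaces with boundary $L$, or $E$ is an analytic surface which meets $L$ only at $0$.
\end{proposition}

\begin{proof}
By Theorem~\ref{t:david}(ii), there are analytic coordinates $(x,y,t)$ in which $L$ is the $x$-axis and $E$ is a Lipschitz graph $t=u(x,y)$. Let $Z:=\{x:u(x,0)=0\}$. If $Z$ is a neighbourhood of $0$, the first alternative holds by Theorem~\ref{t:classical}(i).

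Otherwise, up to a reflection, there are small $0<a<b$ with $[a,b]\cap Z=\emptyset$. Let $x_0:=\min(Z\cap[-b,0])$. We choose a Lipschitz map $\sigma$ of the plane with the following properties. It maps $D_{2b}$ into itself and is the identity outside. On the $x$-axis, it sends $[x_0,a]$ to $x_0$, maps $[a,b]$ affinely onto $[x_0,b]$, and fixes all other points.

Let $\tilde u$ be a small Lipschitz perturbation of $u$, compactly supported in $D_a\setminus\{x_0\}$. The map
\[
\Phi_1(\xi,u(\xi)):=\big(\sigma(\xi),\tilde u(\sigma(\xi))\big)
\]
sends $E\cap L$ into $L$. Linear interpolation with the identity, in the coordinates $(x,y,t)$, is therefore a sliding deformation. Since $\Phi_1(E)$ is contained in the graph of $\tilde u$, the area of this graph is at least that of $E$.

Thus $E$ is a minimal graph over $D_a\setminus\{x_0\}$. A point is removable for Lipschitz solutions, so $u$ is analytic in $D_a$. The analytic function $u(\cdot,0)$ does not vanish identically near $0$, and hence $0$ is an isolated point of $Z$.
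\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:global}]
The faces and the triple curves are the components of the sets of regular points and of $\Y$ points of $E\setminus L$. By compactness, it suffices to prove the finiteness statements near each point of $E$. Away from $L$ they follow from Taylor's theorem.

Assume then that $0\in E\cap L$, and let $X$ be a blow-up limit at $0$. Since $E$ is stationary in $\R^3\setminus L$, it lies in the convex hull of $L$. Hence $X$ lies in a half-space whose boundary contains $\R e_1$. The angle $\theta\in[0,\pi]$ around $\R e_1$ is therefore well defined on $X\setminus\R e_1$.

Along each arc of the link of $X$, the function $\theta$ is either constant or strictly monotone. Arcs of the second kind stay away from $\pm e_1$. If there were any, the maximum of $\theta$ on their union would be attained at a triple point. This is impossible: the three unit tangents there add up to zero, so $\theta$ would increase along one of the arcs.

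Thus $X$ is a union of half-planes bounded by $\R e_1$. They form angles of at least $120^\circ$ and lie in a half-space, so there are at most two of them. We conclude by Theorem~\ref{t:david}(i), Proposition~\ref{p:plane} or Theorem~\ref{t:main}, according to the case.
\end{proof}

\appendix
\section{Examples}

We show that the results above cannot be improved. The first proof is a calibration argument in the spirit of \cite{LM94}.

\begin{proposition}\label{p:examples}
Let $L$ be the $x_1$-axis. Each exponent $\kappa$ of Theorem~\ref{t:precise} is attained by a set which is sliding minimal near $0$. For $\kappa=3/2$, the curve $\gamma$ is not of class $C^{1,\alpha}$ for any $\alpha>1/2$.
\end{proposition}

\begin{proof}
Let $\tanh b_0=1/2$. On the upper half-plane we set $\phi:=z^{\kappa-1}-ib_0$ in cases (a) and (b), and $\phi:=iz^{\kappa-1}-ib_0$ in case (c). We write $\phi=a+ib$ and consider the minimal surface
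\[
X(z):=\Re\int_0^z(\cos\phi,\ \sin\phi,\ -i)\,dz .
\]
It satisfies $X_3=y$ and $\de_xX=\cosh b\,(\cos a,\sin a,0)$, and its unit normal is
\[
\nu=\frac{(-\sin a,\ \cos a,\ \sinh b)}{\cosh b} .
\]
On each half of the real axis, either $a=0$ and $b>-b_0$, or $a=\operatorname{sgn}(x)|x|^{\kappa-1}$ and $b=-b_0$. Near $0$ the surface is thus a $C^1$ graph $x_2=f(x_1,x_3)$ over $\{x_3\ge0\}$, with $\nabla f(0)=(0,1/\sqrt3)$. On each side of the origin, $f(x_1,0)$ is either zero or comparable to $|x_1|^\kappa$. The function $g(x_1):=-\nu_3(x_1,0)=-\tanh b$ satisfies
\begin{equation}\label{e:g}
g\le1/2,\qquad g=1/2\ \text{ where }f(x_1,0)>0 .
\end{equation}
It follows that
\[
E:=\{x_2=f(x_1,|x_3|)\}\cup\{x_3=0,\ 0\le x_2\le f(x_1,0)\}
\]
is a $\V$-configuration for which Theorem~\ref{t:precise} gives the prescribed $\kappa$. We show that $E$ is sliding minimal in $\bB_{r/4}$ for small $r$.

Let $\cQ:=(-r,r)^2\times(-3r,3r)$ and $P:=\{x_3=0,\ x_2\le0\}$. The set $E\cup P$ divides $\cQ$ into $G_0:=\{x_2>f(x_1,|x_3|)\}$ and two regions $G_\pm$, which contain the top and the bottom of $\cQ$ in their closures. Let $\Phi_t$ be a sliding deformation in $\bB_{r/4}$, and let $E':=\Phi_1(E)$. Projecting onto $\{x_2\ge0\}$ does not increase the area, so we may assume that $E'\subset\{x_2\ge0\}$. We extend $\Phi_t$ to a map of $P$ into itself by
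\begin{equation}\label{e:ext}
\Phi_t(x_1,x_2,0):=(x_1,x_2,0)+\tau(x_2)\big(\Phi_t(x_1,0,0)-(x_1,0,0)\big),
\end{equation}
where $\tau$ is a cut-off function with $\tau(0)=1$ and $\tau=0$ for $x_2\le-r/4$. This is a deformation of $E\cup P$ inside $\bB_{r/2}$. By Borsuk's separation theorem \cite[Chapter~XVII]{Dug66}, $E'\cup P$ still separates in $\cQ$ the parts of $G_0$, $G_+$ and $G_-$ lying outside $\overline\bB_{r/2}$.

Let $G$ be the union of the components of $\cQ\setminus(E'\cup P)$ which meet $G_0\setminus\overline\bB_{r/2}$. Then $G\subset\{x_2>0\}$, $\ \de G\cap\cQ\subset E'\cup L$, and $G=G_0$ outside $\overline\bB_{r/2}$. Let $Z$ be the set of points of $(-r,r)\times(0,r)$ above which the vertical section of $G$ is empty, and define $Z_0$ in the same way for $G_0$. Every vertical segment of $\cQ$ over $Z$ meets $E'$, while almost none meets the reduced boundary of $G$. Let $G^s$ be the Steiner symmetrization of $G$ in the direction $x_3$, and let $\cQ^+:=\cQ\cap\{x_3>0\}$. Steiner's inequality \cite[Chapter~14]{Mag12} gives
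\[
\cH^2(E'\cap\cQ)\ge\Per(G;\cQ)+|Z|\ge2\Per(G^s;\cQ^+)+|Z| .
\]

We extend $\nu$ to $\cQ^+$ as a unit vector field independent of $x_2$. It is divergence free, and it is the inner normal of $G_0$. The sets $G^s$ and $G_0$ agree near $\de\cQ$. Their traces on $\{x_3=0,\ x_2>0\}$ are the complements of $Z$ and $Z_0$. By the divergence theorem,
\[
\Per(G^s;\cQ^+)+\int_Zg\ \ge\ \Per(G_0;\cQ^+)+\int_{Z_0}g .
\]
By \eqref{e:g}, we conclude that $\cH^2(E'\cap\cQ)\ge2\Per(G_0;\cQ^+)+|Z_0|=\cH^2(E\cap\cQ)$.
\end{proof}

The second example is suggested in \cite[Section~1.2]{Dav22}. We include the short proof of its minimality.

\begin{proposition}\label{p:smooth}
For every nonempty closed set $K\subset\R$ there are a $C^\infty$ wire $L$ and a sliding minimal set for which $\gamma$ is the $x_1$-axis and $\gamma\cap L=K$.
\end{proposition}

\begin{proof}
Let $\psi\ge0$ be a smooth function with zero set $K$. Let $Y$ be the $\Y$ cone which has the $x_1$-axis as its spine and $\{x_3=0,\ x_2\le0\}$ as one of its sheets. We set
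\[
L:=\{x_3=0,\ x_2=-\psi(x_1)\},\qquad P:=\{x_3=0,\ x_2<-\psi(x_1)\},\qquad E:=Y\setminus P .
\]
Using \eqref{e:ext} in the coordinates $(x_1,x_2+\psi(x_1))$, we extend any sliding deformation of $E$ to a compactly supported deformation of $Y$ which maps $P$ into itself. The cone $Y$ is minimal with respect to all such deformations \cite{Tay76}. Subtracting the area of $P$ in a large ball, we see that $E$ is sliding minimal.
\end{proof}

\end{document}
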